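\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Curr}{Curr}
\newcommand\Z{\mathbf{Z}}
\newcommand\FS{\mathcal{FS}}
\newcommand\GG{\mathcal{G}}
\newcommand\wt\widetilde
\newcommand\abs[1]{\left|#1\right|}

\title{Hyperbolic free-by-surface groups:\\ Grid moves and bending along slabs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each closed orientable surface $S$ of genus $\ge 2$ and each sufficiently large $n$, we construct a Gromov hyperbolic group of the form $F_n \rtimes \pi_1 S$. Thus the quotient of a hyperbolic group by a nonelementary hyperbolic normal subgroup need not be virtually free. The monodromy embeds $\pi_1 S$ in $\Out(F_n)$, with every nontrivial element atoroidal. It is built explicitly from three moves on a cubical grid, by bending along three atoroidal outer automorphisms that fix points of the free splitting complex.
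\end{abstract}

\section{Introduction}

Given a group extension $1 \to F_n \to E \to \Gamma \to 1$ with $n \ge 2$, conjugation in $E$ defines a monodromy homomorphism $\Gamma \to \Out(F_n)$, and the geometry of $E$ is governed by the way this monodromy stretches conjugacy classes. If $E$ is hyperbolic then so is $\Gamma$, by a theorem of Mosher \cite{Mosher96}. In every earlier example that we know of, $\Gamma$ is virtually free. It has been an open question whether $\Gamma$ can be anything else, and in particular whether it can be a closed surface group. Our main results answer that question:

\begin{TheoremA}
For every closed orientable surface $S$ of genus $\ge 2$ and every sufficiently large~$n$, there is an action of $\pi_1 S$ on $F_n$ such that $F_n \rtimes \pi_1 S$ is Gromov hyperbolic.
\end{TheoremA}

\begin{TheoremB}
Let $\Gamma$ be the fundamental group of the closed orientable surface of genus $2$. Let $m \in \{69,70\}$ and $n=(m-1)^2(2m+1)$. There is a homomorphism $\rho \colon \Gamma \to \Aut(F_n)$ such that the following hold:
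\begin{enumerate}
\item\label{ItemUnbounded} No nonzero geodesic current on $F_n$ is bounded along a bi-infinite geodesic of $\Gamma$.
\item\label{ItemHyperbolic} The group $F_n \rtimes_\rho \Gamma$ is hyperbolic.
\item\label{ItemAtoroidal} Every nontrivial element of $\Gamma$ has atoroidal image in $\Out(F_n)$, and the orbit maps from $\Gamma$ to Outer space are quasi-isometric embeddings.
\item\label{ItemElliptic} There is a pants decomposition of the surface, each of whose three curves fixes a point of the free splitting complex $\FS(F_n)$.
\end{enumerate}
\end{TheoremB}

Item~\eqref{ItemUnbounded} is made precise in Definition~\ref{DefBounded}. An outer automorphism is \emph{atoroidal} if none of its positive powers fixes a nontrivial conjugacy class. The values of $m$ were chosen so that the arithmetic can be checked by hand, and we have not tried to make $n$ small.

In the foundational case $\Gamma=\Z$, the extension is hyperbolic if and only if the monodromy is atoroidal \cite{BF92,Brinkmann}. Examples with $\Gamma$ nonabelian free were found by Bestvina, Feighn and Handel \cite{BFH}, and by Mosher when the kernel is a surface group \cite{Mosher97}. Dowdall and Taylor proved that every purely atoroidal subgroup of $\Out(F_n)$ which quasi-isometrically embeds in the free factor complex has a hyperbolic extension \cite{DT}. Free examples containing reducible elements are due to Uyanik \cite{Uyanik} and Ghosh \cite{Ghosh}. The Rips construction \cite{Rips} realizes any finitely presented quotient, but its kernel is not free. For a surface kernel, Kent and Leininger constructed atoroidal surface bundles over surfaces \cite{KL}, without deciding whether their fundamental groups are hyperbolic.

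The work of this paper is divided as follows:
\begin{description}
\item[Sections~\ref{SectionGrid} and~\ref{SectionBending}:] The construction of $\rho$, and item~\eqref{ItemElliptic} of Theorem~B.
\item[Section~\ref{SectionUnbounded}:] A proof of item~\eqref{ItemUnbounded}.
\item[Section~\ref{SectionHyperbolic}:] Proofs of items~\eqref{ItemHyperbolic} and~\eqref{ItemAtoroidal}, and a lemma for adding ranks.
\end{description}
Granting these, we have:

\begin{proof}[Proof of Theorem A]
The surface $S$ covers the surface of genus $2$. Passing to finite index subgroups in Theorem~B~\eqref{ItemHyperbolic}, we obtain hyperbolic groups $F_n \rtimes \pi_1 S$ for the two ranks
$$642736 = 2^4 \cdot 17^2 \cdot 139 \qquad\text{and}\qquad 671301 = 3^3 \cdot 23^2 \cdot 47 .$$
By Lemma~\ref{LemmaSum}, the set of ranks that occur is closed under addition. Since the two ranks above are coprime, that set contains every sufficiently large integer.
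\end{proof}

\subsection*{Methods of proof, based on elliptic atoroidal elements.}
Our starting point is the dichotomy of Handel and Mosher \cite[Theorem B]{HMIII}: an outer automorphism either has a filling lamination and is loxodromic on $\FS(F_n)$, or it has an orbit of uniformly bounded diameter. In a hyperbolic extension of a closed surface group, every infinite order element of the monodromy is pseudo-Anosov, hence loxodromic on the curve complex \cite{FM}. But an atoroidal element of $\Out(F_n)$ can be elliptic on $\FS(F_n)$. It may preserve a free splitting and act hyperbolically on each of many vertex groups, and then its centralizer is large. We use such centralizers to bend.

\paragraph{The Exchange Inequality (Section~\ref{SectionGrid}).}
Let $F_n$ be the fundamental group of the $m \times m \times m$ grid graph. For each coordinate direction $s$ there is a move $\varphi_s$: collapse all edges of direction $s$, permute the resulting parallel edges, and expand again. Let $a_s$ count the edges of direction $s$ in a circuit. For suitable permutations, the move $\varphi_s$ leaves the other two counts $a_t,a_u$ unchanged, and it replaces $a_s$ by a number $a'_s$ with
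$$a_s + a'_s \ge 4(a_t+a_u).$$

\paragraph{Bending along slabs (Section~\ref{SectionBending}).}
Labelling the edges of a theta graph by the three moves gives an action of the fundamental group of a pair of pants. Each boundary curve uses only two of the moves, so it preserves each of the $m$ parallel planes spanned by those two directions. We double the pair of pants, and across each boundary curve we advance the $m$ planes by widely different amounts.

\paragraph{Unbounded currents (Section~\ref{SectionUnbounded}).}
When a geodesic crosses a boundary curve, at most one plane can fail to move a long way. So a circuit with many edges transverse to the planes is greatly stretched. Planes belonging to different boundary curves meet in arcs, so a circuit cannot be concentrated in two families of planes at once. These two facts combine into a ping-pong argument.

\subparagraph{Remarks.}
Several of these ideas have precedents. Combining free subgroups along elements with large centralizer is the method by which Leininger and Reid built surface subgroups of mapping class groups from Veech groups \cite{LR}; their examples contain multitwists, so the extensions are not hyperbolic. Splitting a reducible automorphism into commuting pieces is a simple case of the disintegration of Feighn and Handel \cite{FH}. Reducing hyperbolicity to flaring of conjugacy classes follows \cite{DT}, and deducing flaring from the absence of bounded orbits is the classical argument for quasi-Anosov systems \cite{Mane}. The new ingredient is the grid, which provides a pair of pants whose three boundary curves are atoroidal and are reducible in mutually transverse ways.

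By item~\eqref{ItemElliptic}, our surface subgroups are not convex cocompact. We also do not address hyperbolic extensions with closed surface kernel. Section~\ref{SectionQuestions} contains questions and a partial result.

\section{Grid moves and the Exchange Inequality}
\label{SectionGrid}

\subsection{Terminology review.}
\label{SectionTerms}
Let $F$ be a free group of finite rank $\ge 2$, identified with the fundamental group of a finite graph $G$ with no vertices of valence~$1$. Each nontrivial conjugacy class $\alpha$ of $F$ is represented by a unique \emph{circuit}, meaning a cyclically reduced closed edge path. For an edge $e$ of $G$, let $a_e(\alpha)$ be the number of times this circuit crosses $e$, in either direction.

We need only the following facts about the space $\Curr(F)$ of geodesic currents; see \cite{Kapovich}.
\begin{itemize}
\item $\Curr(F)$ is a metrizable convex cone, on which $\Out(F)$ acts by linear homeomorphisms. Each nontrivial conjugacy class determines a current, equivariantly, and the positive multiples of these currents are dense.
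\item Each $a_e$ extends to a continuous, nonnegative, linear function on $\Curr(F)$. The \emph{length} $\abs{\mu} = \sum_e a_e(\mu)$ is positive for $\mu \ne 0$, and the set of currents of length $1$ is compact.
\end{itemize}
It follows that each automorphism changes lengths by a bounded factor. We also obtain:
\begin{description}
\item[Density Principle:] Suppose that a homogeneous linear equation or weak inequality among finitely many of the numbers $a_e(\varphi\mu)$, with $\varphi \in \Aut(F)$, holds whenever $\mu$ is a conjugacy class. Then it holds for every current $\mu$.
\end{description}

\begin{definition}[Bounded currents]
\label{DefBounded}
Let $\Gamma$ be a hyperbolic group with a fixed finite generating set, and let $\rho$ be a homomorphism from $\Gamma$ to $\Aut(F)$ or $\Out(F)$. For $\mu \in \Curr(F)$ and $\gamma \in \Gamma$, denote $\mu_\gamma = \rho(\gamma)^{-1}\mu$. We say that $\mu$ is \emph{bounded along} a bi-infinite geodesic $(\gamma_j)_{j \in \Z}$ of the Cayley graph if $\sup_j \abs{\mu_{\gamma_j}} < \infty$.
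\end{definition}

Since $\mu_{\gamma\delta} = \rho(\delta)^{-1}\mu_\gamma$, the length $\abs{\mu_\gamma}$ changes by a bounded factor along each edge of the Cayley graph. Boundedness therefore passes to any set within bounded distance of the geodesic.

\subsection{The grid and its three moves}
From here through Section~\ref{SectionUnbounded}, we fix $m \in \{69,70\}$, and the letters $s,t,u$ denote $1,2,3$ in some order.

Let $G$ be the graph with vertex set $\{1,\ldots,m\}^3$, in which two vertices are joined if they agree in two coordinates and differ by $1$ in the remaining one. If the remaining coordinate is the $s^{\text{th}}$, we call the edge an \emph{$s$-edge}. Let $o=(1,1,1)$ and $F=\pi_1(G,o)$. The rank of $F$ is
$$3m^2(m-1) - m^3 + 1 = (m-1)^2(2m+1).$$
Let $a_s(\mu)$ be the sum of $a_e(\mu)$ over all $s$-edges $e$, so that $\abs{\mu} = a_1(\mu)+a_2(\mu)+a_3(\mu)$.

An \emph{$s$-rod} is a component of the union of the $s$-edges. It is an arc with $m-1$ edges. Let $q_s \colon G \to G_s$ be the homotopy equivalence that collapses each $s$-rod to a point. The vertices of $G_s$ form an $m \times m$ square array, and adjacent vertices are joined by a \emph{bundle} of $m$ parallel edges. The edges of a bundle are distinguished by their \emph{heights}: the height of an edge is the $s^{\text{th}}$ coordinate shared by its two endpoints in $G$.

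Color each bundle with one of $0,1,2,3$, so that distinct bundles at a common vertex have distinct colors. For instance, alternate $0,1$ along the rows of the array and $2,3$ along its columns. For each color $\kappa$, define a permutation $\sigma_\kappa$ of $\{1,\ldots,m\}$ by
$$\sigma_\kappa(i) \equiv 17 i + 4\kappa \pmod m .$$

\begin{lemma}[Separation Property]
\label{LemmaSeparation}
If $(\kappa,i) \ne (\kappa',i')$ then $\abs{i-i'} + \abs{\sigma_\kappa(i) - \sigma_{\kappa'}(i')} \ge 4$.
\end{lemma}

\begin{proof}
We may assume that $\abs{i-i'} \le 3$. The difference $\sigma_\kappa(i) - \sigma_{\kappa'}(i')$ is congruent modulo $m$ to $d = 17(i-i') + 4(\kappa-\kappa')$. If $i=i'$ then $4 \le \abs{d} \le 12$, and otherwise $5 \le \abs{d} \le 63$. Since $m \ge 67$, every integer congruent to $d$ has absolute value $\ge 4$.
\end{proof}

\begin{definition}[Grid moves]
Let $\theta_s$ be the automorphism of the graph $G_s$ which fixes every vertex and which, in each bundle of color $\kappa$, takes the edge of height $i$ to the edge of height $\sigma_\kappa(i)$. The \emph{grid move} in direction $s$ is the automorphism
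$$\varphi_s = (q_s)_*^{-1} \circ (\theta_s)_* \circ (q_s)_* \in \Aut(F).$$
\end{definition}

\subsection{The Exchange Inequality and two consequences}
For an $s$-rod $R$, let $a_R$ be the sum of $a_e$ over the edges of $R$. Let $h_R$ be one half of the sum of $a_e$ over those $t$-edges and $u$-edges that have an endpoint on $R$.

\begin{proposition}[The Exchange Inequality]
\label{PropExchange}
Let $\mu$ be a current, and let $\mu'$ be $\varphi_s\mu$ or $\varphi_s^{-1}\mu$.
\begin{enumerate}
\item\label{ItemBundles} For each bundle of $G_s$, the sum of $a_e$ over that bundle is the same for $\mu$ and for $\mu'$.
\item\label{ItemExchange} For each $s$-rod $R$, we have $a_R(\mu) + a_R(\mu') \ge 4 h_R(\mu)$.
\item\label{ItemRodBound} For each $s$-rod $R$, we have $a_R(\mu) \le (m-1) h_R(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Density Principle we may assume that $\mu$ is a conjugacy class $\alpha$. The function $h_R$ is half of a sum over bundles, so~\eqref{ItemBundles} implies $h_R(\mu)=h_R(\mu')$. The statements are therefore symmetric in $\mu$ and $\mu'$, and we may assume that $\mu' = \varphi_s\alpha$.

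Since rods are trees, deleting the $s$-edges from the circuit $\alpha$ leaves a circuit $\bar\alpha$ in $G_s$. The circuit in $G_s$ representing $\varphi_s\alpha$ is $\theta_s(\bar\alpha)$. This proves~\eqref{ItemBundles}.

The circuit $\bar\alpha$ passes exactly $h_R(\alpha)$ times through the vertex $q_s(R)$. Each such visit arrives and leaves along two distinct edges, whose colors and heights we denote $(\kappa,i)$ and $(\kappa',i')$. By the choice of coloring, these two pairs are distinct. In $G$ the two edges are attached to $R$ at positions $i$ and $i'$, so this visit contributes $\abs{i-i'} \le m-1$ to $a_R(\alpha)$. This proves~\eqref{ItemRodBound}. The corresponding visit of $\theta_s(\bar\alpha)$ contributes $\abs{\sigma_\kappa(i)-\sigma_{\kappa'}(i')}$ to $a_R(\varphi_s\alpha)$, so~\eqref{ItemExchange} follows from the Separation Property.
\end{proof}

The sum of $h_R$ over all $s$-rods is $a_t+a_u$. Summing Proposition~\ref{PropExchange} over rods, we obtain:

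\begin{corollary}
\label{CorGlobal}
Let $\mu$ be a current and let $\mu' = \varphi_s^{\pm1}\mu$.
\begin{description}
\item[Two Directions Property:] $a_t(\mu)+a_u(\mu) \ge \abs{\mu}/m$.
\item[Doubling Property:] If $a_s(\mu) \le \frac12\abs{\mu}$, then $\abs{\mu'} \ge 2\abs{\mu}$ and $a_s(\mu') \ge \frac34\abs{\mu'}$.
\end{description}
\end{corollary}

\begin{proof}
Let $h = a_t(\mu)+a_u(\mu) = a_t(\mu')+a_u(\mu')$. Item~\eqref{ItemRodBound} gives $a_s(\mu) \le (m-1)h$, which is the first property. If $a_s(\mu) \le \frac12\abs{\mu}$, then $a_s(\mu) \le h$ and $\abs{\mu} \le 2h$. Item~\eqref{ItemExchange} then gives $a_s(\mu') \ge 3h$, and the second property follows.
\end{proof}

The conclusion of the Doubling Property implies its hypothesis for each of the other two directions. So once the property has been applied, the length continues to double under any sequence of moves in which consecutive directions are distinct.

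\section{Bending along slabs: The construction of $\rho$}
\label{SectionBending}

\subsection{Slabs and the bending automorphisms}
\label{SectionSlabs}
Fix a cyclic permutation $(s,t,u)$ of $(1,2,3)$, and denote
$$c_u = \varphi_t^{-1}\varphi_s \in \Aut(F).$$
For $1 \le k \le m$, the \emph{plane} $\Pi_k$ is the subgraph of $G$ spanned by the vertices whose $u^{\text{th}}$ coordinate is $k$. The \emph{slab} $\Pi_k^+$ is the union of $\Pi_k$ with the adjacent halves of the $u$-edges that touch it. The slabs cover $G$, and they meet one another only at midpoints of $u$-edges.

The \emph{$k^{\text{th}}$ slab counts} of a current are the three numbers $a_s^k$, $a_t^k$, $b^k$ defined as follows. The first two are the sums of $a_e$ over the $s$-edges and over the $t$-edges of $\Pi_k$. The number $b^k$ is one half of the sum of $a_e$ over the $u$-edges that touch $\Pi_k$. Each $u$-edge touches exactly two planes, so
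\begin{equation}
\label{EqSpread}
\sum_k b^k = a_u \qquad\text{and}\qquad b^k \le \tfrac12 a_u \quad\text{for each $k$.}
\end{equation}
The $t$-edges of $\Pi_k$ form a union of bundles of $G_s$, and so do the $u$-edges that touch $\Pi_k$. Also, the sum of $h_R$ over the $s$-rods in $\Pi_k$ is $a_t^k+b^k$. Proposition~\ref{PropExchange} therefore shows that $\varphi_s^{\pm1}$ preserves $a_t^k$ and $b^k$, and that
\begin{equation}
\label{EqSlabExchange}
a_s^k(\mu) + a_s^k(\varphi_s^{\pm1}\mu) \ge 4\bigl(a_t^k(\mu)+b^k(\mu)\bigr).
\end{equation}
The same statements hold with $s$ and $t$ interchanged.

\begin{lemma}[The Bending Lemma]
\label{LemmaBending}
There exist an integer $p \ge 1$ and an automorphism $z_u \in \Aut(F)$ commuting with $c_u$, with the following property. For each current $\mu$, each $\psi \in \langle\varphi_s,\varphi_t\rangle$ and each $k$, the two currents
$$\psi z_u \mu \qquad\text{and}\qquad \psi c_u^{25pk}\mu$$
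have the same $k^{\text{th}}$ slab counts.
\end{lemma}

\begin{proof}
Let $M \subset G$ be the finite set consisting of $o$ and the midpoints of the $u$-edges. Consider the fundamental groupoid $\GG = \pi_1(G,M)$ and its subgroupoids $\GG_k = \pi_1(\Pi_k^+, M \cap \Pi_k^+)$. A \emph{slab automorphism} is an automorphism of $\GG$ that fixes the object $o$ and preserves each $\GG_k$. Every slab automorphism restricts to an automorphism of $F$. By van Kampen's theorem, any automorphisms of the groupoids $\GG_k$ which fix all objects fit together to form a slab automorphism.

The collapse $q_s$ is injective on $M$, and it restricts to a homotopy equivalence from each slab to its image. The map $\theta_s$ preserves each of those images, permutes $q_s(M)$, and fixes $q_s(o)$. The formula defining $\varphi_s$ therefore defines a slab automorphism. The same holds for $\varphi_t$, and hence for $\psi$ and $c_u$.

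Choose $p \ge 1$ so that $c_u^p$ fixes every object of $\GG$. Define $z_u$ to be the slab automorphism whose restriction to $\GG_k$ is $c_u^{25pk}$, for each $k$. It commutes with $c_u$ on each $\GG_k$, hence on $\GG$.

The slab automorphisms $\psi z_u$ and $\psi c_u^{25pk}$ agree on $\GG_k$. By the Density Principle, it remains to show that if $\chi$ is a slab automorphism and $\alpha$ is a circuit, then the $k^{\text{th}}$ slab counts of $\chi\alpha$ depend only on $\alpha$ and on the restriction of $\chi$ to $\GG_k$. This is clear when $\alpha$ lies in a plane, because then $\chi\alpha$ lies in the same plane.

Otherwise, cut $\alpha$ at the midpoints of $u$-edges. This expresses $\alpha$ as a cyclic concatenation of nontrivial reduced paths, each lying in one slab, with consecutive paths lying in different slabs. Apply $\chi$ to each of these paths, and reduce the result within its slab. The new paths are again nontrivial, and consecutive ones lie in different slabs, so there is no cancellation between them. Their concatenation is thus the circuit $\chi\alpha$. Its intersection with $\Pi_k^+$ consists of the $\chi$-images of the pieces of $\alpha$ in $\Pi_k^+$, which proves the claim.
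\end{proof}

\subsection{The surface group}
\label{SectionSurface}
Let $\Theta$ be the graph with two vertices $v,w$ and three edges $\epsilon_1,\epsilon_2,\epsilon_3$, each oriented from $v$ to $w$. For each cyclic permutation $(s,t,u)$ of $(1,2,3)$, let $\ell_u = \epsilon_s \bar\epsilon_t$, a loop based at $v$. Let $\Theta'$ be a second copy of $\Theta$, with primed notation. Form a $2$-complex $\Sigma$ from $\Theta \sqcup \Theta'$ by adding, for each $u$, an edge $\eta_u$ from $v$ to $v'$ and a $2$-cell with boundary
$$\ell_u \, \eta_u \, \bar\ell'_u \, \bar\eta_u .$$
In other words, we attach an annulus joining $\ell_u$ to $\ell'_u$. The graph $\Theta$ is a spine of a pair of pants whose boundary curves are $\ell_1,\ell_2,\ell_3$. So $\Sigma$ is the double of that pair of pants, the closed orientable surface of genus $2$. The core curves of the three annuli are called the \emph{cuffs}. Let $\Gamma = \pi_1(\Sigma,v)$.

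To each oriented edge of $\Sigma$ we assign a \emph{transport} in $\Aut(F)$:
$$\tau(\epsilon_s) = \tau(\epsilon'_s) = \varphi_s, \qquad \tau(\eta_u) = z_u .$$
A reversed edge has the inverse transport, and for an edge path we set $\tau(e_1 \cdots e_l) = \tau(e_l) \circ \cdots \circ \tau(e_1)$. Then $\tau(\ell_u) = \tau(\ell'_u) = c_u$. Since $z_u$ commutes with $c_u$, the boundary of each $2$-cell has trivial transport. Hence $\tau$ depends only on the homotopy class of a path rel endpoints, and we obtain the homomorphism of Theorem~B:
$$\rho \colon \Gamma \to \Aut(F), \qquad \rho(\gamma) = \tau(\gamma)^{-1}.$$

\begin{proof}[Proof of Theorem B~\eqref{ItemElliptic}]
The automorphism $\rho(\ell_u) = c_u^{-1}$ is a slab automorphism. It therefore preserves the graph of groups obtained from $G$ by collapsing each plane $\Pi_k$ to a vertex, and that graph of groups is a free splitting of $F$.
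\end{proof}

\paragraph{A counterexample.} The bending must distinguish between the slabs. If $z_u$ were replaced by a power of $c_u$, then the resulting homomorphism would take values in the free product of transports along $\Theta$, and so would factor through the free group $\pi_1\Theta$. It would have infinite kernel, and the extension would contain $\Z^2$.

\subsection{Trees, cuff lines and strips}
Let $\wt\Sigma$ be the universal cover of $\Sigma$, with a base vertex $\tilde v$ over $v$. Given a current $\mu$ and a vertex $x \in \wt\Sigma$, let $\mu_x$ be the result of applying to $\mu$ the transport along any edge path from $\tilde v$ to $x$. For $x = \gamma\tilde v$ this is the current $\mu_\gamma$ of Definition~\ref{DefBounded}.

Each component of the preimage of $\Theta \sqcup \Theta'$ is a trivalent tree, which we call simply a \emph{tree} of $\wt\Sigma$. Its edges are labelled $1,2,3$, with one edge of each label at each vertex. If $x,y$ are the endpoints of an edge labelled $s$, then $\mu_y = \varphi_s^{\pm1}\mu_x$.

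A \emph{cuff line} is a line in a tree whose edges alternate between two labels $s,t$. The third label $u$ is its \emph{normal direction}. Two distinct cuff lines in the same tree are either disjoint, or they meet in a single edge and have distinct normal directions.

A \emph{strip} is a lift of one of the three annuli. Each strip has two \emph{sides}, which are cuff lines with the same normal direction $u$, and each cuff line is a side of exactly one strip. By Proposition~\ref{PropExchange}~\eqref{ItemBundles} and the Bending Lemma, the numbers $b^k(\mu_x)$ and $a_u(\mu_x)$ are constant as $x$ varies over the vertices of both sides of a strip.

\begin{definition}[Bridges]
Let $L \ne L'$ be cuff lines in the same tree. If they are disjoint, the \emph{bridge} from $L$ to $L'$ is the shortest path from $L$ to $L'$. If they meet, a \emph{bridge} from $L$ to $L'$ is a path of length zero at one of their common vertices. An \emph{infinite bridge} from $L$ is a ray in the tree that meets $L$ only in its initial vertex.
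\end{definition}

The first edge of a bridge from $L$, if it has any edges, is labelled by the normal direction of $L$. Likewise, the last edge of a bridge to $L'$ is labelled by the normal direction of $L'$.

\section{Unbounded currents: Item~\eqref{ItemUnbounded} of Theorem B}
\label{SectionUnbounded}

\subsection{An outline: Parallel and transverse currents}
Fix a nonzero current $\mu$. Let $L$ be a cuff line with normal direction $u$, and let $x$ be a vertex of $L$. We say that $\mu$ is
$$\text{\emph{transverse} at $(L,x)$ if } \ a_u(\mu_x) \ge \frac{\abs{\mu_x}}{2m}, \qquad\quad \text{\emph{parallel} at $(L,x)$ if } \ a_u(\mu_x) \le \frac{\abs{\mu_x}}{2m}.$$
The terms refer to the planes $\Pi_k$ of the grid. At least one of the two always holds. In Section~\ref{SectionBridges} we show that crossing a bridge turns a parallel current into a transverse one, without shortening it. In Section~\ref{SectionStrips} we show that crossing a strip turns a transverse current into a parallel one, and greatly lengthens it. In Section~\ref{SectionFinish} we follow a geodesic by an alternating sequence of bridges and strips.

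\subsection{Crossing a bridge}
\label{SectionBridges}

\begin{lemma}
\label{LemmaBridge}
Suppose that $\mu$ is parallel at $(L,x)$.
\begin{enumerate}
\item If a bridge from $L$ to $L'$ begins at $x$ and ends at $y$, then $\mu$ is transverse at $(L',y)$ and $\abs{\mu_y} \ge \abs{\mu_x}$.
\item If an infinite bridge from $L$ begins at $x$, then $\abs{\mu_y}$ is unbounded as $y$ varies along it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be the normal direction of $L$, and in the first case let $u'$ be that of $L'$. If the bridge has length zero then $x=y$ and $u \ne u'$. The Two Directions Property then gives
$$a_{u'}(\mu_x) \ge \frac{\abs{\mu_x}}{m} - a_u(\mu_x) \ge \frac{\abs{\mu_x}}{2m}.$$
Otherwise the first edge of the bridge is labelled $u$, and $a_u(\mu_x) \le \frac12\abs{\mu_x}$. Consecutive edges have distinct labels, so the Doubling Property applies to each edge in turn, and the length at least doubles at every step. If the bridge is finite then its last edge is labelled $u'$, and so $a_{u'}(\mu_y) \ge \frac34\abs{\mu_y}$.
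\end{proof}

\subsection{Crossing a strip}
\label{SectionStrips}
The next proposition is the heart of the proof. It puts no restriction on how far one travels along a strip while crossing it.

\begin{proposition}[The Strip Inequality]
\label{PropStrip}
Let $x,x'$ be any two vertices on opposite sides of a strip with normal direction $u$, and let $A = a_u(\mu_x) = a_u(\mu_{x'})$. Then
$$\abs{\mu_x} \cdot \abs{\mu_{x'}} \ge 8m^3 A^2 .$$
\end{proposition}

Before proving the proposition, we apply it:

\begin{corollary}
\label{CorStrip}
Let $L,L'$ be the two sides of a strip, in either order, and let $x \in L$ and $x' \in L'$ be vertices. If $\mu$ is transverse at $(L,x)$, then $\mu$ is parallel at $(L',x')$ and $\abs{\mu_{x'}} \ge 2m\abs{\mu_x}$.
\end{corollary}

\begin{proof}
Transversality says that $\abs{\mu_x} \le 2mA$, and in particular $A>0$. The Strip Inequality then gives $\abs{\mu_{x'}} \ge 4m^2A$. Both conclusions follow.
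\end{proof}

\begin{proof}[Proof of the Strip Inequality]
We may assume that $A>0$. Let $(s,t,u)$ be in cyclic order. Enumerate the vertices on the side over $\Theta$ as $x_j$, and those on the side over $\Theta'$ as $x'_j$ ($j \in \Z$), so that $x_0$ and $x'_0$ are joined by a lift of $\eta_u$ and the indices increase in the direction of $\ell_u$ and $\ell'_u$. The edge $[x_j,x_{j+1}]$ is labelled $s$ if $j$ is even and $t$ if $j$ is odd. Denoting $\nu = \mu_{x_0}$, we have
\begin{equation}
\label{EqTransport}
\mu_{x_{2j}} = c_u^j\nu, \qquad \mu_{x_{2j+1}} = \varphi_s c_u^j\nu, \qquad \mu_{x'_{2j}} = c_u^j z_u\nu, \qquad \mu_{x'_{2j+1}} = \varphi_s c_u^j z_u\nu .
\end{equation}
The statement is symmetric in $x$ and $x'$, so we may write $x=x_i$ and $x'=x'_{i'}$.

\medskip\noindent\textbf{Step 1: Choosing a slab that moves.}
By~\eqref{EqTransport} and the Bending Lemma, the $k^{\text{th}}$ slab counts at $x'_{i'}$ are equal to the $k^{\text{th}}$ slab counts at $x_{l(k)}$, where
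$$l(k) = i' + 50pk .$$
Distinct values of $l(k)$ differ by at least $50$, so at most one index $k$ satisfies $\abs{l(k)-i} < 25$. By~\eqref{EqSpread}, the numbers $b^k(\nu)$ for the remaining indices have sum at least $A/2$. We may therefore fix an index $k$ such that, with $l=l(k)$ and $b=b^k(\nu)$,
\begin{equation}
\label{EqChoice}
\abs{l-i} \ge 25 \qquad\text{and}\qquad b \ge \frac{A}{2m}.
\end{equation}

\medskip\noindent\textbf{Step 2: A convex sequence.}
Define
$$y_j = \begin{cases} a_t^k(\mu_{x_j}) & \text{if $j$ is even,} \\ a_s^k(\mu_{x_j}) & \text{if $j$ is odd,} \end{cases} \qquad\qquad w_j = y_j + b .$$
Thus $y_j$ is the slab count that is unchanged across the edge $[x_j,x_{j+1}]$. Across that edge the other one of $a_s^k,a_t^k$ changes from $y_{j-1}$ to $y_{j+1}$. By~\eqref{EqSlabExchange} we have $y_{j-1}+y_{j+1} \ge 4(y_j+b)$, and hence
\begin{equation}
\label{EqConvex}
w_{j-1}+w_{j+1} \ge 4w_j \qquad\text{and}\qquad w_j \ge b \qquad\text{for all $j \in \Z$.}
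\end{equation}
The number $w_i$ is the sum of two slab counts of $\mu_x$, and by Step 1 the number $w_l$ is the sum of two slab counts of $\mu_{x'}$. Since $b \le A$, it follows that
\begin{equation}
\label{EqBelowLength}
w_i \le \abs{\mu_x} \qquad\text{and}\qquad w_l \le \abs{\mu_{x'}} .
\end{equation}

\medskip\noindent\textbf{Step 3: Growth.}
If $w_{j+1} \ge w_j$, then~\eqref{EqConvex} gives $w_{j+2} \ge 3w_{j+1}$, and the same holds with the order of the indices reversed. Let $j_0$ be an index between $i$ and $l$, inclusive, at which $w_j$ is smallest. Moving away from $j_0$ in either direction, we obtain
$$w_i \ge 3^{\abs{i-j_0}-1}\, b \qquad\text{and}\qquad w_l \ge 3^{\abs{l-j_0}-1}\, b .$$
Multiply these inequalities and use~\eqref{EqChoice} and~\eqref{EqBelowLength}:
$$\abs{\mu_x} \cdot \abs{\mu_{x'}} \ge 3^{\abs{l-i}-2}\, b^2 \ge \frac{3^{23}}{4m^2}\,A^2 .$$
Finally, $3^{23} > 9 \cdot 10^{10} > 32 \cdot 70^5 \ge 32m^5$.
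\end{proof}

\subsection{Finishing the proof: Following a geodesic}
\label{SectionFinish}

\begin{lemma}
\label{LemmaTracking}
Let $(\gamma_j)$ be a bi-infinite geodesic of $\Gamma$. One of the following lies within bounded distance of the set $\{\gamma_j\tilde v\}$:
\begin{enumerate}
\item\label{ItemInTree} a bi-infinite path without backtracking in one of the trees; or
\item\label{ItemBroken} the union of a sequence of bridges, indexed by an interval of at least two integers, such that any two consecutive bridges issue from opposite sides of a strip. Each bridge that has two neighbors in the sequence is a bridge between the two corresponding cuff lines. A first or last bridge, if there is one, is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\Sigma$ a hyperbolic metric in which the cuffs are geodesics. The lifts of the cuffs cut $\wt\Sigma$ into closed convex regions, each containing one tree. The retractions of the two pairs of pants onto $\Theta$ and $\Theta'$ lift to retractions of these regions onto their trees. These retractions are quasi-isometries, they move points a uniformly bounded distance, and they take each boundary geodesic onto the corresponding cuff line.

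The set $\{\gamma_j\tilde v\}$ is at finite Hausdorff distance from a hyperbolic geodesic $g$. If $g$ lies in one region, then its image under the retraction is a bi-infinite quasigeodesic in a tree. That image contains the line joining its two ends, and~\eqref{ItemInTree} holds.

Otherwise $g$ crosses a nonempty, locally finite sequence of lifts of cuffs, transversely. Between consecutive crossings, $g$ runs through one region and joins two distinct boundary geodesics. The image of this segment is a path in a tree joining two distinct cuff lines, and any such path contains a bridge between them. If there is a last crossing, the remaining ray of $g$ stays in one region. Its image is a quasigeodesic ray starting on a cuff line $L$. This ray does not converge to an end of $L$, because crossing geodesics have no common ideal endpoint. It therefore contains an infinite bridge from $L$. A first crossing is treated in the same way, and~\eqref{ItemBroken} holds.
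\end{proof}

\begin{proof}[Proof of Theorem B~\eqref{ItemUnbounded}]
Let $\mu \ne 0$, and let $(\gamma_j)$ be a bi-infinite geodesic. Each edge of $\wt\Sigma$ changes lengths by a bounded factor. So it suffices to show that $\abs{\mu_x}$ is unbounded on the set given by Lemma~\ref{LemmaTracking}.

\smallskip\textbf{Case 1: A path in a tree.} Choose a vertex $x$ of the path, and let $s \ne t$ be the labels of the two edges of the path at $x$. At least one of $a_s(\mu_x)$, $a_t(\mu_x)$ is $\le \frac12\abs{\mu_x}$. Leave $x$ along the corresponding edge. By the Doubling Property, the length doubles at every step from then on.

\smallskip\textbf{Case 2: A sequence of bridges.} Choose one of the strips in the sequence, one of its sides $L$, and the vertex $x \in L$ at which the adjacent bridge issues. If $\mu$ is transverse at $(L,x)$, travel along the sequence in the direction that begins by crossing the strip. Otherwise $\mu$ is parallel at $(L,x)$, and we travel in the direction that begins with the bridge.

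By induction using Lemma~\ref{LemmaBridge} and Corollary~\ref{CorStrip}, the current is transverse whenever we enter a strip and parallel whenever we enter a bridge. No bridge decreases the length, and each strip multiplies it by at least $2m$. Either we cross infinitely many strips, or we arrive at an infinite bridge. In both cases the length is unbounded.
\end{proof}

\section{Hyperbolicity: Items~\eqref{ItemHyperbolic} and~\eqref{ItemAtoroidal} of Theorem B}
\label{SectionHyperbolic}

In Sections~\ref{SectionFlaring} and~\ref{SectionBundle}, we allow $F$ to be any free group of finite rank $\ge 2$, and $\Gamma$ to be any hyperbolic group. We consider a homomorphism $\rho \colon \Gamma \to \Out(F)$ satisfying:
\begin{description}
\item[Unboundedness Hypothesis:] No nonzero current is bounded along a bi-infinite geodesic of $\Gamma$.
\end{description}

\subsection{From unboundedness to flaring}
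\label{SectionFlaring}

\begin{lemma}
\label{LemmaFlaring}
Under the Unboundedness Hypothesis, for each $\lambda>1$ there is an integer $r \ge 1$ such that for every geodesic $(\gamma_j)_{-r \le j \le r}$ of $\Gamma$ and every current $\mu$,
$$\max\bigl\{\abs{\mu_{\gamma_{-r}}},\abs{\mu_{\gamma_r}}\bigr\} \ge \lambda\abs{\mu_{\gamma_0}} .$$
\end{lemma}

\begin{proof}
Suppose that for each $r$ there is a counterexample, normalized so that $\abs{\mu_{\gamma_0}}=1$. Let $M_r$ be the maximum of $\abs{\mu_{\gamma_j}}$ over $-r \le j \le r$, attained at $j=j_r$.

If $M_r$ is bounded along a subsequence, translate each geodesic so that $\gamma_0=1$, replacing $\mu$ by $\mu_{\gamma_0}$. The Cayley graph is locally finite and the set of currents of length $1$ is compact, so we may pass to a limit. This gives a bi-infinite geodesic and a current of length $1$ which is bounded along it, a contradiction.

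If $M_r \to \infty$, then $r-\abs{j_r} \to \infty$. This is because the lengths at the two endpoints are less than $\lambda$, and each edge changes length by a bounded factor. Translate so that $\gamma_{j_r}=1$, and replace $\mu$ by $\mu_{\gamma_{j_r}}/M_r$. Passing to a limit gives the same contradiction.
\end{proof}

\subsection{From flaring to hyperbolicity}
\label{SectionBundle}
Consider an extension $1 \to F \to E \to \Gamma \to 1$ with monodromy $\rho$. Generate $E$ by a basis of $F$ together with a lift of each generator of $\Gamma$. The projection between the Cayley graphs of $E$ and $\Gamma$ is a metric graph bundle in the sense of Mj and Sardar. Its fibers are the cosets of $F$, each a copy of the Cayley tree of $F$. We write $\|f\|$ for the word length of $f \in F$.

We use the following case of their combination theorem, which generalizes that of Bestvina and Feighn \cite{BF92}. Its remaining hypotheses hold automatically here, because the base is hyperbolic and the fibers are regular trees of valence $\ge 3$.

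\begin{theorem}[{\cite[Theorem 4.3]{MS}}]
\label{TheoremMS}
The group $E$ is hyperbolic, provided that for every $K \ge 1$ there exist $r$ and $M$ with the following property. Let $(g_j)$ and $(g'_j)$ be $K$-quasi-isometric lifts to $E$ of the same geodesic $(\gamma_j)_{-r \le j \le r}$ of $\Gamma$, and let $f_j = g_j^{-1}g'_j \in F$. If $\|f_0\| \ge M$, then $\max\{\|f_{-r}\|,\|f_r\|\} \ge 2\|f_0\|$.
\end{theorem}

The next proposition is in essence the conjugacy flaring criterion of \cite{DT}. We include its short proof.

\begin{proposition}
\label{PropHyperbolic}
If $\rho$ satisfies the Unboundedness Hypothesis, then $E$ is hyperbolic.
\end{proposition}

\begin{proof}
The length of a conjugacy class in $G$ is comparable, up to a fixed multiplicative constant, to its cyclically reduced length in the basis of $F$. Taking $\lambda$ large enough in Lemma~\ref{LemmaFlaring}, we obtain an integer $r$ for which its conclusion holds for conjugacy classes, with cyclically reduced lengths and with factor $4$.

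Consider two lifts as in Theorem~\ref{TheoremMS}. For each $j$ we can write $g_{j+1} = g_j \, \tilde d_j \, k_j$, where $\tilde d_j$ is the chosen lift of the generator $\gamma_j^{-1}\gamma_{j+1}$ and $k_j \in F$. The element $k_j$ lies in a ball of $E$ whose radius depends only on $K$, so $\|k_j\|$ is bounded in terms of $K$. Similarly $g'_{j+1} = g'_j \, \tilde d_j \, k'_j$. Thus
$$f_{j+1} = k_j^{-1}\,\bigl(\tilde d_j^{-1} f_j \, \tilde d_j\bigr)\,k'_j .$$
Iterating in both directions, we find automorphisms $\Phi_\pm$ of $F$, representing $\rho(\gamma_0^{-1}\gamma_{\pm r})^{-1}$ and belonging to a finite set that depends only on $r$, such that
$$\|f_{\pm r}\| \ge \|\Phi_\pm(f_0)\| - C .$$
Here and below, $C$ denotes a constant depending only on $K$ and $r$.

Since $F$ has rank $\ge 2$, there is a basis element or its inverse $d$ such that the word $f_0d$ is cyclically reduced. For one choice of sign, $\Phi_\pm(f_0d)$ has cyclically reduced length at least $4\|f_0\|$. For that sign we obtain $\|f_{\pm r}\| \ge 4\|f_0\| - C$, and this is at least $2\|f_0\|$ once $\|f_0\|$ is large enough. Theorem~\ref{TheoremMS} now applies.
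\end{proof}

\begin{proof}[Proof of Theorem B~\eqref{ItemHyperbolic} and~\eqref{ItemAtoroidal}]
Item~\eqref{ItemUnbounded} is the Unboundedness Hypothesis, so Proposition~\ref{PropHyperbolic} gives item~\eqref{ItemHyperbolic}.

Suppose that $\gamma \ne 1$ and that a positive power of $\rho(\gamma)$ fixes a nontrivial conjugacy class. The corresponding current has bounded length on the cyclic group $\langle\gamma\rangle$, which is at finite Hausdorff distance from a bi-infinite geodesic. This contradicts item~\eqref{ItemUnbounded}. Hence $\rho(\gamma)$ is atoroidal, and in particular $\Gamma$ embeds in $\Out(F)$.

It remains to bound distances in Outer space from below, the upper bound being automatic. Let $r$ be given by Lemma~\ref{LemmaFlaring} for $\lambda=2$. Consider a geodesic $1=\gamma_0,\ldots,\gamma_N=\gamma$, and let $\alpha$ be a shortest circuit in $G$. Denote $A_i = \abs{\alpha_{\gamma_{ir}}}$ for $0 \le i \le N/r$. By the choice of $\alpha$ we have $A_1 \ge A_0$. If $A_i \ge A_{i-1}$, then Lemma~\ref{LemmaFlaring} gives $A_{i+1} \ge 2A_i$. So $\rho(\gamma)^{-1}$ stretches $\alpha$ by at least a fixed multiple of $2^{N/r}$. This is a linear lower bound for the Lipschitz distance between the corresponding orbit points.
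\end{proof}

\subsection{Other ranks and other quotients}
The last remaining piece of the proof of Theorem~A is the following:

\begin{lemma}
\label{LemmaSum}
Let $\Gamma$ be a torsion free group acting on finitely generated free groups $F'$ and $F''$. If $F' \rtimes \Gamma$ and $F'' \rtimes \Gamma$ are hyperbolic, then so is $(F' * F'') \rtimes \Gamma$.
\end{lemma}

\begin{proof}
The last group is the amalgam of the first two along $\Gamma$. In each of them, $\Gamma$ is a retract and hence is quasiconvex. It is also malnormal. To see this, suppose that $f\gamma f^{-1} \in \Gamma$, where $\gamma \in \Gamma$ and $f \in F'$ are nontrivial. Projecting to $\Gamma$ gives $f\gamma f^{-1}=\gamma$, so $\langle f,\gamma\rangle \cong \Z^2$, which is impossible in a hyperbolic group. An amalgam of two hyperbolic groups along a subgroup that is quasiconvex and malnormal in both is hyperbolic \cite{BF92}.
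\end{proof}

\begin{corollary}
For every cocompact Fuchsian group $\Gamma$, there is a hyperbolic group of the form $F_n \rtimes \Gamma$ with $n \ge 2$.
\end{corollary}

\begin{proof}
Let $\Gamma_0$ be a normal subgroup of finite index which is a closed orientable surface group. By Theorem~A it acts on a free group $F$ with $F \rtimes \Gamma_0$ hyperbolic. Induce this to an action of $\Gamma$ on the free product $F^*$ of copies of $F$ indexed by $\Gamma/\Gamma_0$. The subgroup $\Gamma_0$ preserves each copy, and acts on it by the original action precomposed with an automorphism of $\Gamma_0$. Repeated use of Lemma~\ref{LemmaSum} shows that $F^* \rtimes \Gamma_0$ is hyperbolic, and this group has finite index in $F^* \rtimes \Gamma$.
\end{proof}

\section{Questions and a partial result for the free factor complex}
\label{SectionQuestions}

The cuffs are not fully irreducible, so the subgroups of Theorem~B do not quasi-isometrically embed in the free factor complex. We can however arrange that some elements are fully irreducible, and hence loxodromic on both the free factor complex and the free splitting complex:

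\begin{proposition}
For some $n$, there is a closed orientable surface subgroup of $\Out(F_n)$ which contains fully irreducible elements and whose associated extension is hyperbolic.
\end{proposition}

\begin{proof}
Start with $\rho$ as in Theorem~B. Among the nontrivial free factors of $F$ whose conjugacy class is preserved by a finite index subgroup of $\Gamma$, including $F$ itself, choose one of least rank. Call it $B$, and call the subgroup $\Gamma'$. By Theorem~B~\eqref{ItemAtoroidal}, the rank of $B$ is at least $2$. Since $B$ is its own normalizer there is an induced homomorphism $\Gamma' \to \Out(B)$, and it is injective by the same item.

The natural map $\Curr(B) \to \Curr(F)$ is $\Gamma'$-equivariant and changes lengths by a bounded factor. Each bi-infinite geodesic of $\Gamma'$ is at finite Hausdorff distance from one of $\Gamma$. So $\Gamma' \to \Out(B)$ satisfies the Unboundedness Hypothesis, and its extension is hyperbolic by Proposition~\ref{PropHyperbolic}.

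A finitely generated subgroup of $\Out(B)$ either contains a fully irreducible element, or virtually preserves the conjugacy class of a proper nontrivial free factor \cite{HMSubgroups}. For $\Gamma'$, the second alternative is excluded by the choice of $B$.
\end{proof}

We do not know the answers to the following.

\medskip\noindent\textbf{Questions:}
\begin{itemize}
\item Does some $\Out(F_n)$ contain a closed surface group that quasi-isometrically embeds in the free factor complex, or at least in $\FS(F_n)$?
\item Are there hyperbolic extensions of finitely generated nonabelian free groups by torsion free groups of cohomological dimension $\ge 3$? Our construction bends along cyclic subgroups, so it does not reach such groups.
\item What is the least rank $n$ for which a hyperbolic extension of $F_n$ by a closed surface group exists?
\end{itemize}

\end{document}
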